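\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dom}{dom}
\newcommand{\meet}{\wedge}
\newcommand{\cK}{\mathcal K}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\bZ}{\mathbf Z}
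\newcommand{\bQ}{\mathbf Q}

\title{On generic automorphisms of meet-trees and other ordered structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $\aleph_0$-categorical structure which interprets an infinite linear order, and in particular an unstable NIP one, has no generic pair of automorphisms. The universal homogeneous meet-tree of any arity does have a generic automorphism, while the universal homogeneous partial order has ample generics.
\end{abstract}

\section{Introduction}

Let $M$ be a countable structure and $G=\Aut(M)$. A tuple in $G^n$ is \emph{generic} if its orbit under simultaneous conjugation is comeagre. If generic tuples of every length exist, then $G$ has \emph{ample generics}, and consequently has the small index property and automatic continuity \cite{KR07}.

Macpherson asked whether an ultrahomogeneous $\aleph_0$-categorical structure with the strict order property can have ample generics (see \cite[Chapter 7, Question 10]{Sin17}). Kaplan, Rzepecki and Siniora \cite{KRS19} pointed out that the atomless Boolean algebra is such a structure, by \cite{Kwi12}, and proposed to study the question for NIP structures. They proved that the universal homogeneous meet-tree $\bT_\infty$ has a generic automorphism but no generic pair. They also ruled out generic pairs for the trees $\bT_k$ of finite arity $k\geq2$. They left open whether these trees have generic automorphisms, and asked for the right generalisation of their results.

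We prove the following.

\begin{mainthm}\leavevmode
\begin{enumerate}
\item Let $M$ be a countable $\aleph_0$-categorical structure which interprets an infinite linear order, possibly with parameters. Then no open subgroup of $\Aut(M)$ has a generic pair. This applies whenever $M$ is NIP and unstable.
\item For every $k$ with $2\leq k\leq\infty$, the tree $\bT_k$ has a generic automorphism and no generic pair. So does every dense coloured meet-tree $\bT_\kappa$ of Section~\ref{sec:prelim}.
\item In (1), the linear order cannot be replaced by a partial order with infinite chains, even for structures homogeneous in one binary relation: the universal homogeneous partial order has ample generics. Nor can $\aleph_0$-categoricity be dropped: some infinite linearly ordered Fra\"iss\'e limit has ample generics.
\end{enumerate}
(See Corollaries~\ref{cor:params} and~\ref{cor:nip}, and Theorems~\ref{thm:trees}, \ref{thm:poset} and~\ref{thm:ordered}.)
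\end{mainthm}

Thus the answer to Macpherson's question is negative under NIP, and positive without NIP even in a finite relational language. Part (3) also answers the question of Kuske and Truss \cite{KT01} about generic tuples of the universal partial order, and gives the small index property and automatic continuity for its automorphism group. The opposite answer was announced in \cite{KP20}, but the authors have since noted in that preprint that their proof has a gap.

For (1), we show that finitely many values of a pair of automorphisms never determine how the orbit of a moved point is ordered. This is also the obstruction in the result of Hodkinson and Truss for $(\bQ,<)$ (see \cite{Tru07} and \cite[Lemma 6.1.1]{Sin17}), where one modifies the pair at an extreme point of a partial orbit. In a general structure, a partial orbit may define cuts beyond all of its points, and these may restrict such a modification. We therefore first arrange that both automorphisms have orbits converging to one cut, and then conjugate only one of them. For the partial order the opposite happens: finitely many auxiliary points, which encode a finite automaton, do determine the whole orbit. For (2), we use the criterion of Truss \cite{Tru92}, as in \cite{KRS19}, but we find amalgamation bases by modifying total automorphisms.

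The paper is arranged as follows. Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:nopair} proves (1), and Section~\ref{sec:ample} proves (3). Section~\ref{sec:amalg} amalgamates trees with automorphisms within prescribed arities, Section~\ref{sec:orbits} describes orbits in trees, and Section~\ref{sec:bases} deduces (2).

We close the introduction with related work and a question. Generic pairs have been excluded for various particular structures and families: ordered Fra\"iss\'e limits satisfying additional amalgamation conditions \cite{Slu10,KM19}, Wa\.zewski dendrites \cite{Duc19}, ordered ultrametric spaces \cite{Mal19} and, most recently, two-sorted ultrametric spaces \cite{BKKM26}. The last four papers also construct generic automorphisms of tree-like structures. Part (2) covers Droste's countable $2$-homogeneous trees (Remark~\ref{rem:droste}). Generic maps of those trees are discussed in \cite[Section 4]{LT14}, with the emphasis on endomorphisms; we have not determined how far that discussion overlaps with (2).

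Kwiatkowska and Malicki \cite{KM19} asked whether a linearly ordered Fra\"iss\'e limit can have ample generics. By (1) and (3), it can, but not if it is infinite and $\aleph_0$-categorical. They also asked the following.

\begin{question}
Is there a nontrivial extremely amenable non-archimedean Polish group with ample generics?
\end{question}

Corollary~\ref{cor:ea} shows that there is no Roelcke precompact one. We do not settle the general case.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Generic tuples}

Structures may have countably many sorts. A countable structure is $\aleph_0$-categorical if its automorphism group has finitely many orbits on each finite product of sorts. We write $G_A$ for the pointwise stabiliser of $A$ in $G$, and $\bF_n$ for the free group of rank $n$.

Let $\cK$ be a Fra\"iss\'e class of finitely generated structures with limit $M$. The class $\cK^n$ consists of the pairs $(A,\bar p)$, where $A\in\cK$ and $\bar p$ is an $n$-tuple of isomorphisms between finitely generated substructures of $A$. An embedding $(A,\bar p)\to(B,\bar q)$ is an embedding $e\colon A\to B$ with $e\circ p_i\subseteq q_i\circ e$ for all $i$. We write JEP for the joint embedding property.

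Following \cite{KRS19}, we say that $\cK^n$ has \emph{EAP} (also called weak amalgamation) if every $(A,\bar p)$ has an extension $(B,\bar q)$ any two extensions of which can be amalgamated over $(A,\bar p)$. It has \emph{CAP} if $(B,\bar q)$ can be chosen so that they can be amalgamated over $(B,\bar q)$.

\begin{fact}\label{fact:kr}
The group $\Aut(M)$ has a generic $n$-tuple if and only if $\cK^n$ has JEP and EAP.
\end{fact}
\begin{proof}
For finite structures this is \cite[Theorem 6.2]{KR07}; see also \cite{Tru92,Iva99}. The finitely generated case is in \cite[Section 3]{Mal19}.
\end{proof}

\begin{remark}\label{rem:total}
Let $(A,\bar p)\subseteq(B,\bar q)$ with $B\subseteq M$. Suppose that for any $\bar f_1,\bar f_2\in\Aut(M)^n$ extending $\bar q$, the structures $(M,\bar f_1)$ and $(M,\bar f_2)$ have embeddings which agree on $A$ into some $(D,\bar h)$, where $\bar h\in\Aut(D)^n$ and the age of $D$ lies in $\cK$. Then any two extensions of $(B,\bar q)$ can be amalgamated over $(A,\bar p)$. Indeed, embed them in $M$ over $B$, extend the partial automorphisms to total ones, and take the substructure of $D$ generated by the two images.
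\end{remark}

\subsection*{Trees}

A \emph{meet-tree} is a partial order in which the points below any given point form a chain and any two points $x,y$ have an infimum $x\meet y$. A \emph{subtree} is a subset closed under $\meet$. We often use the implication
\[
x\meet y>x\meet z\ \Longrightarrow\ y\meet z=x\meet z.
\]
It shows that the subtree generated by a set consists of the meets of pairs from that set. The \emph{cones at $x$} are the classes of the equivalence relation $y\meet z>x$ on $\{y: y>x\}$.

\begin{definition}
Let $\kappa=(k_1,\dots,k_r)$, where $k_i\in\{1,2,\dots,\infty\}$ and at least one $k_i$ is greater than $1$. A \emph{$\kappa$-tree} is a meet-tree whose points are coloured with $1,\dots,r$, with at most $k_i$ cones at each point of colour $i$. We call $k_i$ the \emph{arity} of such a point.
\end{definition}

By the usual back-and-forth argument, there is a unique nonempty countable $\kappa$-tree $\bT_\kappa$ such that:
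\begin{itemize}
\item it has no least element;
\item every colour occurs between any two distinct comparable points;
\item there are exactly $k_i$ cones at each point of colour $i$.
\end{itemize}
It is $\aleph_0$-categorical, and it is the Fra\"iss\'e limit of the class $\cK_\kappa$ of finite $\kappa$-trees. Each of its cones is isomorphic to $\bT_\kappa$. For $\kappa=(k)$ we get $\bT_k$.

\section{Linear orders exclude generic pairs}\label{sec:nopair}

Until Theorem~\ref{thm:nopair}, we fix a countable $\aleph_0$-categorical structure $M$, in a countable language, with a sort $L$ carrying a $\emptyset$-definable linear order. Put $G=\Aut(M)$.

A \emph{cut} is an initial segment of $L$, possibly $\emptyset$ or $L$. The cuts form a complete linear order $\hat L$, which is compact in the order topology. We identify $a\in L$ with the cut $\{x:x\leq a\}$. For $f\in G$, the set $\Fix(f)$ of cuts fixed by $f$ is closed.

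For a finite $A\subseteq M$, let $\Def(A)$ be the set of cuts fixed by $G_A$. By $\aleph_0$-categoricity, these are the $A$-definable cuts, and there are finitely many of them. An \emph{$A$-interval} is an open interval of $\hat L$ between consecutive elements of $\Def(A)$.

\begin{lemma}\label{lem:move}
If $x\leq y$ lie in the same $A$-interval, then $v(x)>y$ for some $v\in G_A$.
\end{lemma}
\begin{proof}
The supremum of the $G_A$-orbit of $x$ belongs to $\Def(A)$, so it is greater than $y$.
\end{proof}

The next lemma is an analogue, for intervals, of Neumann's separation lemma.

\begin{lemma}\label{lem:separate}
If $K\subseteq\hat L\setminus\Def(A)$ is compact, then $vK\cap K=\emptyset$ for some $v\in G_A$.
\end{lemma}
\begin{proof}
We may assume that $K=C_1\cup\dots\cup C_r$, where the $C_i$ are closed intervals contained in distinct $A$-intervals. Since $G_A$ preserves each $A$-interval, we need $vC_i\cap C_i=\emptyset$ for all $i$. We use induction on $r$, the case $r=0$ being trivial.

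By Lemma~\ref{lem:move}, there is $t\in G_A$ with $tC_r>C_r$. By induction, there is $v\in G_A$ which moves the convex hull of $C_i\cup tC_i$ off itself for each $i<r$. Then both $t^{-1}v$ and $vt$ move $C_i$ off itself for each $i<r$. If $vC_r\cap tC_r=\emptyset$, then $t^{-1}v$ is as required. Otherwise, take $y\in vC_r\cap tC_r$. Then $vtC_r>y>C_r$, so $vt$ is as required.
\end{proof}

To apply this to the fixed cuts of an automorphism, we must stop them from accumulating at definable cuts. We use the shift of an iterated ultrapower, a classical source of automorphisms.

\begin{lemma}\label{lem:isolate}
For every $f\in G$ and finite $A\subseteq M$, there is $f'\in G$ which agrees with $f$ on $A$ and for which $\Fix(f')\setminus\Def(A)$ is compact.
\end{lemma}
\begin{proof}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\bN$. Call a set $Y\subseteq\bN^{\bZ}$ which depends only on the coordinates in $[-m,m]$ \emph{large} if
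\[
(\mathcal U n_{-m})(\mathcal U n_{-m+1})\cdots(\mathcal U n_m)\quad \bar n\in Y,
\]
where $(\mathcal Un)$ means ``for $\mathcal U$-almost all $n$''. This does not depend on $m$, and defines a shift-invariant ultrafilter on the algebra of sets depending on finitely many coordinates.

Let $M^*$ consist of the functions from $\bN^{\bZ}$ to a sort of $M$ which depend on finitely many coordinates, modulo equality on a large set. \L o\'s's theorem holds with its usual proof, so the constant functions make $M^*$ an elementary extension of $M$. The formula
\[
(Fx)\big((n_j)_j\big)=f\big(x((n_{j+1})_j)\big)
\]
defines an automorphism $F$ of $M^*$ which extends $f$.

Suppose that $c\in\Def(A)$ is fixed by $f$, is nonempty, and has no largest element. Let $c^*$ be the set defined in $M^*$ by the same formula. Choose an increasing sequence $(d_n)$ cofinal in $c$, and define $e\in c^*$ by $e(\bar n)=d_{n_0}$. Then $(F^je)(\bar n)=f^j(d_{n_j})$.

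Any $x\in c^*$ is represented by a function with values in $c$ which, for some $j>0$, depends only on coordinates below $j$. The sequence $(f^j(d_n))_n$ is increasing and cofinal in $c$. Hence, once the coordinates below $j$ are fixed, we have $x(\bar n)<f^j(d_{n_j})$ for all but finitely many $n_j$. So $x<F^je$, and the $F$-orbit of $e$ is cofinal in $c^*$. In the same way, if $f$ fixes $c\in\Def(A)$ and $L\setminus c$ is nonempty with no least element, then the complement of $c^*$ contains a point whose $F$-orbit is coinitial in it.

Take a countable elementary substructure $(N,F)$ of $(M^*,F)$ containing $M$ and these finitely many points. By $\aleph_0$-categoricity, there is an isomorphism $N\to M$ fixing $A\cup f(A)$ pointwise. It carries $F$ to some $f'\in G$ which agrees with $f$ on $A$.

Suppose that $f'$ fixes $c\in\Def(A)$. Then so does $f$. Either $c$ is empty, or it has a largest element, or some $f'$-orbit is cofinal in it. In each case, $c$ is not a limit from the left of other cuts fixed by $f'$. The same holds on the right. Hence every element of $\Fix(f')\cap\Def(A)$ is isolated in $\Fix(f')$, and the lemma follows.
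\end{proof}

\begin{proposition}\label{prop:flexible}
Let $a\in L$, and let $O\subseteq G^2$ be an open set containing a pair $(f_0,g_0)$ whose members do not both fix $a$. Then there are words $u,w\in\bF_2$ and pairs $(f,g),(f,g')\in O$ such that
\[
u(f,g)(a)<w(f,g)(a)\qquad\text{and}\qquad u(f,g')(a)>w(f,g')(a).
\]
\end{proposition}
\begin{proof}
Choose a finite $D\ni a$ such that every pair agreeing with $(f_0,g_0)$ on $D$ lies in $O$. Put $A=D\cup g_0(D)$. By Lemma~\ref{lem:isolate}, there are $f,g$ agreeing with $f_0,g_0$ on $A$ such that $\Fix(f)\setminus\Def(A)$ and $\Fix(g)\setminus\Def(A)$ are compact. Conjugating $g$ by an element of $G_A$ does not change it on $D$. So by Lemma~\ref{lem:separate}, applied to the union of these two sets, we may assume that they are disjoint. Now $(f,g)\in O$, and every cut fixed by both $f$ and $g$ is in $\Def(A)$.

Let $s\in\hat L$ be the supremum of the $\langle f,g\rangle$-orbit of $a$. This orbit is not a single point, so it has no largest element. Both $f$ and $g$ fix $s$, so $s\in\Def(A)$. Therefore $s$ is isolated in $\Fix(f)\cup\Fix(g)$, and there is a point $b=\gamma(f,g)(a)$, with $\gamma\in\bF_2$, such that neither $f$ nor $g$ fixes a cut in $[b,s)$. It follows that the $f$-orbit and the $g$-orbit of $b$ both have supremum $s$.

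Let $B$ consist of $A$ and of all the points visited when the letters of $\gamma(f,g)$ are applied to $a$ one at a time, including $b$. Since $\Def(B)$ is finite, there are $m,n\in\bZ$ such that $g^n(b)<f^m(b)$ and these points lie in the same $B$-interval. By Lemma~\ref{lem:move}, there is $v\in G_B$ with $vg^n(b)>f^m(b)$.

Put $g'=vgv^{-1}$. By the choice of $B$, we have $(f,g')\in O$ and $\gamma(f,g')(a)=b$. Moreover, $g'^n(b)=vg^n(b)>f^m(b)$. If $x,y$ are the free generators of $\bF_2$, then $u=y^n\gamma$ and $w=x^m\gamma$ are as required.
\end{proof}

\begin{theorem}\label{thm:nopair}
If $L$ is infinite, then every diagonal conjugacy class in $G^2$ is meagre.
\end{theorem}
\begin{proof}
Suppose that the class of $(f,g)$ is not meagre, and let $a\in L$. Since $G_a$ has countable index in $G$, the $G_a$-orbit of $(f,g)$ is not meagre either. So it is dense in some nonempty open set $O$.

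For $u,w\in\bF_2$, the set of pairs $(f',g')$ with $u(f',g')(a)<w(f',g')(a)$ is clopen and $G_a$-invariant. Hence it contains $O$ or is disjoint from $O$. By Proposition~\ref{prop:flexible}, all pairs in $O$ fix $a$. One of them is $G_a$-conjugate to $(f,g)$, so $f$ and $g$ fix $a$.

As $a$ was arbitrary, the class of $(f,g)$ lies in $H^2$, where $H$ is the kernel of the action on $L$. Every $G_A$ with $A$ finite has finitely many orbits on the infinite set $L$. So the closed subgroup $H$ is not open, and is therefore nowhere dense. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:params}
If a countable $\aleph_0$-categorical structure $M$ interprets an infinite linear order with parameters, then no open subgroup $W$ of $\Aut(M)$ has a generic $n$-tuple for any $n\geq2$.
\end{corollary}
\begin{proof}
Choose a finite set $A$ containing the parameters such that $V=\Aut(M)_A\leq W$. Naming $A$ and adding the order as a sort, we see that Theorem~\ref{thm:nopair} applies to $V$. A diagonal conjugacy class in $W^2$ is a countable union of $V$-orbits, each contained in $V^2$ or disjoint from it. So it meets the open set $V^2$ in a meagre set. Finally, the first two coordinates of a generic tuple would form a generic pair.
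\end{proof}

\begin{corollary}\label{cor:nip}
If $M$ is countable, $\aleph_0$-categorical and NIP, and some open subgroup of $\Aut(M)$ has a generic pair, then $M$ is stable.
\end{corollary}
\begin{proof}
By a theorem of Simon \cite{Sim21}, every unstable NIP $\aleph_0$-categorical structure interprets an infinite linear order.
\end{proof}

\begin{corollary}\label{cor:ea}
If $G$ is a nontrivial, Roelcke precompact, extremely amenable closed subgroup of $S_\infty$, then every diagonal conjugacy class in $G^2$ is meagre.
\end{corollary}
\begin{proof}
By \cite[Theorem 2.4]{Tsa12}, $G$ acts oligomorphically on each finite union of its orbits on $\bN$. So it is the automorphism group of an $\aleph_0$-categorical structure whose sorts are these orbits. By extreme amenability, $G$ preserves a linear order on $\bN$. Hence any orbit with more than one point is infinite, and Theorem~\ref{thm:nopair} applies.
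\end{proof}

\section{Ordered structures with ample generics}\label{sec:ample}

In this section, $n\geq1$ is arbitrary, $\Gamma=\bF_n$ has basis $s_1,\dots,s_n$, and $\Lambda=\{s_1^{\pm1},\dots,s_n^{\pm1}\}$. We identify $n$-tuples of automorphisms with actions of $\Gamma$.

\subsection*{The universal partial order}

Let $\bP$ be the Fra\"iss\'e limit of the class $\cK$ of finite partial orders. Given $(A,\bar p)\in\cK^n$, we form its freest extension to an action of $\Gamma$. All the comparabilities in it follow from $(A,\bar p)$, so the task is to enforce the incomparabilities by finitely many conditions. For one automorphism, the use of auxiliary orbits for this purpose goes back to \cite{KT01}. Our auxiliary points are the states of an automaton reading reduced words, in the spirit of Benois's work on rational subsets of free groups \cite{Ben69}.

\begin{theorem}\label{thm:poset}
The group $\Aut(\bP)$ has ample generics.
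\end{theorem}
\begin{proof}
Disjoint unions give JEP for $\cK^n$. To prove EAP, fix $(A,\bar p)\in\cK^n$, and write $p_{s_i}=p_i$ and $p_{s_i^{-1}}=p_i^{-1}$.

\medskip\noindent\textbf{Step 1: the free extension.}
Consider the least preorder on $\Gamma\times A$ in which
\begin{itemize}
\item $(\gamma,a)\leq(\gamma,b)$ whenever $a\leq b$ in $A$, and
\item $(\gamma t,a)$ and $(\gamma,p_t(a))$ are equivalent whenever $t\in\Lambda$ and $a\in\dom p_t$.
\end{itemize}
Let $X$ be the associated partial order. The group $\Gamma$ acts on it by left multiplication. We write $\gamma a$ for the class of $(\gamma,a)$, and $a$ for the class of $(1,a)$.

For a downward closed set $D\subseteq A$ and $t\in\Lambda$, let $D\cdot t$ be the downward closure in $A$ of $\{a\in\dom p_t:p_t(a)\in D\}$. For a reduced word $\gamma=t_1\cdots t_m$, put $D\cdot\gamma=(\cdots(D\cdot t_1)\cdots)\cdot t_m$. For $b\in A$, put $D_b=\{a\in A:a\leq b\}$.

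\begin{claim*}
For $a,b\in A$ and $\gamma\in\Gamma$, we have $\gamma a\leq b$ in $X$ if and only if $a\in D_b\cdot\gamma$.
\end{claim*}

The implication from right to left follows by induction on the length of $\gamma$. For the converse, it suffices to see that $E=\{(\gamma,a):a\in D_b\cdot\gamma\}$, which contains $(1,b)$, is downward closed in the preorder. It is downward closed in each $\{\gamma\}\times A$. Every generating equivalence can be written so that the word $\gamma t$ is reduced, by replacing $t$ with $t^{-1}$ if necessary. Since $p_t$ preserves the order, for any downward closed $D$ and any $a\in\dom p_t$ we have
\[
a\in D\cdot t\iff p_t(a)\in D.
\]
Taking $D=D_b\cdot\gamma$, we get that $(\gamma t,a)\in E$ if and only if $(\gamma,p_t(a))\in E$. This proves the claim.

In particular, $A$ is an induced suborder of $X$, and the action of $s_i$ extends $p_i$.

\medskip\noindent\textbf{Step 2: the auxiliary points.}
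Let $Q$ be the finite set of symbols $z_{D,t}$, where $D\subseteq A$ is downward closed and $t\in\Lambda\cup\{1\}$. Add to $X$ new, distinct points $\gamma z$, for $\gamma\in\Gamma$ and $z\in Q$. Order the resulting $\Gamma$-set $X'$ by the transitive closure of the order of $X$ and the relations
\begin{align}
\gamma z_{D,t}&<\gamma a &&(a\in A\setminus D),\label{eq:out}\\
\gamma z_{D,t}&<\gamma s\,z_{D\cdot s,\,s} &&(s\in\Lambda,\ s\neq t^{-1}).\label{eq:step}
\end{align}
No point of $X$ lies below a new point. A nonempty chain of relations \eqref{eq:step} multiplies $\gamma$ by a nonempty reduced word, so it cannot be a cycle. Hence $X'$ is a partial order on which $\Gamma$ acts, and it induces the original order on $X$.

Put $z_b=z_{D_b,1}$ for $b\in A$. The new points $\geq z_b$ are the points $\gamma z_{D_b\cdot\gamma,\,t}$, where $t$ is the last letter of $\gamma$ (or $1$ if $\gamma=1$). By the claim, the points of $X$ reached from these by \eqref{eq:out} are exactly those $x$ with $x\not\leq b$. These form an upward closed subset of $X$. Thus:
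\begin{itemize}
\item[(a)] $z_b\not\leq b$ in $X'$;
\item[(b)] if $\gamma a\not\leq b$ in $X$, then a chain of relations \eqref{eq:step} and \eqref{eq:out} leads from $z_b$ to $\gamma a$.
\end{itemize}
Let $B=A\cup Q\cup\Lambda Q$, with the order induced from $X'$, and let $q_i$ be the restriction of $s_i$ to $B\cap s_i^{-1}B$. Then $(B,\bar q)\in\cK^n$ extends $(A,\bar p)$.

\medskip\noindent\textbf{Step 3: amalgamation.}
Regard $B$ as a suborder of $\bP$, and consider any action of $\Gamma$ on $\bP$ in which each $s_i$ extends $q_i$. The generating relations of Step 1 hold in $\bP$, so $\gamma a\mapsto\gamma a$ is a well-defined, equivariant, order-preserving map $X\to\bP$. The relations \eqref{eq:out} and \eqref{eq:step} with $\gamma=1$ hold in $B$, so they hold in $\bP$ for all $\gamma$.

Suppose that $\gamma a\not\leq b$ in $X$. By (b), $z_b<\gamma a$ in $\bP$. By (a), $z_b\not\leq b$ in $B$, and hence in $\bP$. So $\gamma a\not\leq b$ in $\bP$. By equivariance, the map $X\to\bP$ is an embedding, and it is the identity on $A$.

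Given two such actions, we therefore obtain partial orders $Y_1,Y_2$ with $\Gamma$-actions which we may take to intersect exactly in $X$. Order $Y_1\cup Y_2$ by letting a point of $Y_1\setminus X$ be comparable with a point of $Y_2\setminus X$ only when a point of $X$ lies between them. This is the usual amalgam of partial orders, and $\Gamma$ acts on it by automorphisms. By Remark~\ref{rem:total}, $\cK^n$ has EAP, and Fact~\ref{fact:kr} completes the proof.
\end{proof}

\subsection*{A linearly ordered example}

\begin{theorem}\label{thm:ordered}
There is a Fra\"iss\'e class of finite linearly ordered relational structures whose limit is infinite and has ample generics.
\end{theorem}
\begin{proof}
Let $\mathcal C$ be the class of countable, possibly empty, linear orders equipped with arbitrary unary functions $e_1,e_2,\dots$. If $B_1,B_2\in\mathcal C$ intersect in a common substructure $A$, their \emph{canonical amalgam} is $B_1\cup B_2$, where for $x\in B_1\setminus A$ and $y\in B_2\setminus A$ we put $x<y$ unless $y<a<x$ for some $a\in A$. If automorphisms of $B_1$ and $B_2$ restrict to the same automorphism of $A$, then their union is an automorphism of this amalgam.

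\begin{claim*}
If $A\in\mathcal C$ is generated by $a_1,\dots,a_m$, then any partial automorphisms $p_1,\dots,p_n$ of $A$ extend to automorphisms of some finitely generated $B\in\mathcal C$ containing $A$.
\end{claim*}

By amalgamating repeatedly to enlarge the domains and ranges, we get $A'\supseteq A$ in $\mathcal C$ with an action of $\Gamma$ in which $s_i$ extends $p_i$. We may assume that $A'$ is generated by the points $\gamma a_j$. Form $B$ by adding points $t_\gamma$, for $\gamma\in\Gamma$, above all of $A'$, ordered according to a left-invariant linear order on $\Gamma$. Let the first $2n$ functions send $t_\gamma$ to the points $t_{\gamma s}$ for $s\in\Lambda$, let the next $m$ send it to the points $\gamma a_j$, and let the others fix it. Then $t_1$ generates $B$, and $\delta t_\gamma=t_{\delta\gamma}$ extends the action of $\Gamma$ to $B$. This proves the claim.

Start with a one-point structure, and close under finitely generated substructures, canonical amalgams, and one choice of $B$ for each $n$ and each $(A,\bar p)$ with finitely generated domains. Each round adds countably many isomorphism types. We obtain a Fra\"iss\'e class $\cK$ of finitely generated structures, with an infinite limit $M$.

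By the claim, the members of $\cK^n$ with total automorphisms are cofinal, and they amalgamate canonically over one another, including over the empty one. So $\cK^n$ has JEP and CAP for all $n$, and $M$ has ample generics by Fact~\ref{fact:kr}. Finally, replace the functions by a relation for each orbit of $\Aut(M)$ on finite tuples. This gives an ultrahomogeneous, linearly ordered relational structure with the same automorphism group.
\end{proof}

\section{Amalgamating automorphisms of meet-trees}\label{sec:amalg}

Meet-trees with an automorphism have the amalgamation property, but those of bounded arity do not \cite[Lemma 4.16, Proposition 4.17]{KRS19}. The lemma below is a version of the remedy suggested in \cite[Remark 4.18]{KRS19}.

\begin{definition}
A nonempty $\kappa$-tree is \emph{full} if it has exactly $k_i$ cones at each point of colour $i$, whenever $k_i$ is finite.
\end{definition}

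\begin{lemma}\label{lem:amalg}
Let $T_1,T_2$ be $\kappa$-trees with automorphisms $\tau_1,\tau_2$. Suppose that $S=T_1\cap T_2$ is a common full subtree, and that $\tau_1,\tau_2$ restrict to the same automorphism of $S$. Then there is a $\kappa$-tree $D$ with an automorphism $\tau$ such that $(T_j,\tau_j)\subseteq(D,\tau)$ for $j=1,2$.
\end{lemma}
\begin{proof}
A cone of $T_j$ at $s\in S$ can miss $S$ only if $s$ has infinite arity. We may remove all such cones and reattach them, as separate cones, at the end. So assume that there are none.

Call $z,z'\in T_j\setminus S$ equivalent if the intervals $[z\meet z',z]$ and $[z\meet z',z']$ miss $S$. The classes, which we call \emph{gaps}, are convex subtrees. For a gap $Z$, let $Z^-$ be the set of points of $S$ below some (equivalently, every) point of $Z$. Let $Z^+$ be the set of points of $S$ above some point of $Z$. The \emph{spine} of $Z$ consists of its points which lie below a point of $S$, and the \emph{position} of $Z$ is the pair $(Z^-,Z^+)$. There are two kinds of gaps.

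\begin{itemize}
\item[(a)] $Z^+\neq\emptyset$. Suppose that $z<s$ and $z'<s'$, with $z,z'\in Z$ and $s,s'\in S$. Then $s\meet s'\in S$ is above $z\meet z'$ and comparable with $z$ and $z'$, so it is above both. Hence the spine is a chain lying below all of $Z^+$. For any $s\in Z^+$, it follows that
\begin{equation}\label{eq:position}
Z^+=\{s'\in S:s\meet s'\notin Z^-\},
\end{equation}
and that $\pi(z)=z\meet s$ is the largest point of the spine which is $\leq z$, for $z\in Z$.

\item[(b)] $Z^+=\emptyset$. For $z\in Z$ and $s\in S$, the point $z\meet s$ is not in $Z$, so it is $\leq$ some point of $Z^-$. Since every cone at a point of $S$ meets $S$, it follows that $Z^-$ has no largest element. It also follows that $Z^-$ is a maximal chain of $S$.
\end{itemize}
In both cases, a gap of $T_j$ is determined by its position.

For each position $P=(P^-,P^+)$ occurring in $T_1$ or $T_2$, we define a meet-tree $Z_P$. If only one of the trees has a gap in this position, let $Z_P$ be that gap. Suppose that they have gaps $Z_1$ and $Z_2$, respectively. In case (a), let $Z_P=Z_1\cup Z_2$, with the spine of $Z_1$ placed below all of $Z_2$; its spine is the union of the two spines. In case (b), let $Z_P$ consist of $Z_1$, $Z_2$ and a new root below both. The new roots all get one fixed colour of arity at least $2$.

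Let $D$ be the union of $S$ and all the $Z_P$. Put $P^-$ below all of $Z_P$, put the spine of $Z_P$ below all of $P^+$, and take the transitive closure. Points of different $Z_P$ are then comparable only through a point of $S$, so this is a partial order inducing the given orders on $T_1$ and $T_2$.

To see that the points below a given point form a chain, it suffices to compare the spines in distinct positions $P_1,P_2$ with a common $s\in P_1^+\cap P_2^+$. By \eqref{eq:position}, the initial segments $P_1^-,P_2^-$ of $\{s'\in S:s'<s\}$ are distinct, and a point in their difference lies between the two spines.

Next we check that meets exist. Meets in $S$ (by \eqref{eq:position}) and in each $Z_P$ remain meets in $D$. Let $z\in Z_P$ and $z'\notin Z_P$. If $z'$ is $\geq$ some point of $P^+$, then $z\meet z'=\pi(z)$. Otherwise, $z$ and $z'$ have the same common lower bounds as $s$ and $z'$, where $s$ is any point of $P^+$ in case (a), and any point of $P^-$ with $s\not\leq z'$ in case (b). Using these rules at most twice computes every meet. The same rules hold in $T_j$, so $T_j$ is a subtree of $D$.

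Every cone of $D$ at a point of $S$ meets $S$. If $x$ lies in a gap $Z_j\subseteq Z_P$, then the points above $x$ and outside $Z_j$, if any, all lie in the cone at $x$ containing $P^+$. So no point of $T_j$ acquires a new cone. The new roots have two cones each. Hence $D$ is a $\kappa$-tree.

Finally, $\tau_1$ and $\tau_2$ act on positions in the same way. So $\tau_1\cup\tau_2$ extends, by permuting the new roots, to an automorphism of $D$.
\end{proof}

\section{Axes and regions}\label{sec:orbits}

From now on, $T=\bT_\kappa$. The regions defined below are the tree analogue of the orbitals of an automorphism of $\bQ$. They contain the spiral and comb orbits of \cite{KRS19}.

\begin{definition}
Let $\sigma\in\Aut(T)$. If $x<\sigma^nx$ for some $n\in\bZ$, the convex hull $I$ of the chain $\{\sigma^{nj}x:j\in\bZ\}$ is an \emph{axis} of $\sigma$. Its \emph{region} $R(I)$ is the set of points which are $\geq$ some, but not all, points of $I$. For $z\in R(I)$, let $\pi(z)$ be the largest point of $I$ which is $\leq z$; it equals $z\meet y$ for any $y\in I$ with $y\not\leq z$.

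A \emph{piece} of $\sigma$ is a region, or a singleton $\{z\}$ with $z$ periodic. In the latter case, the axis of the piece is $\{z\}$, and $\pi(z)=z$.
\end{definition}

Every piece is a convex subtree, and $\sigma$ permutes the pieces with finite orbits.

\begin{lemma}\label{lem:pieces}
Distinct pieces $P,P'$ of $\sigma$ are disjoint. Moreover, let $b,b'$ be points on their respective axes, and let $z\in P$ and $z'\in P'$.
\begin{enumerate}
\item If $b<b'$, then $z\meet z'=\pi(z)$.
\item If $b,b'$ are incomparable, then $z\meet z'=b\meet b'$, and this point is periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ and $n$ be as in the definition. For $j\neq0$, the map $\sigma^{nj}$ preserves $R(I)$, commutes with $\pi$ and moves every point of $I$. So $R(I)$ has no periodic points. Also, any $y\in R(I)\setminus I$ is incomparable with $\sigma^{nj}y$, and hence lies on no axis. Two axes with a common point are equal, since both are the convex hull of its orbit under a common power of $\sigma$. If two regions share a point, the larger of its two projections lies in both regions and on one of the axes. It then lies on both axes, so the regions coincide.

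For the rest, note that if $y<b'$ and $y\notin P'$, then $y<z'\meet b'$. Indeed, these two points are comparable, $z'\meet b'\in P'$, and $P'$ is convex. The same holds for $P$.

In (1), this gives $b<z'$. As $z'\notin P$, it lies above the whole axis of $P$, so $z\meet z'=\pi(z)$.

In (2), put $m=b\meet b'$. If $m\in P$, then $b'$ lies above the whole axis of $P$, which includes $b$. So $m\notin P$, and likewise $m\notin P'$. Hence $m<z\meet b$ and $m<z'\meet b'$, which gives $z\meet z'=m$. A power of $\sigma$ preserving both $P$ and $P'$ therefore fixes $m$.
\end{proof}

\begin{remark}\label{rem:surgery}
Let $C$ be a cone at a periodic point of $\sigma$. The distinct cones among the $\sigma^jC$ are disjoint, since their base points are equal or incomparable. Suppose that there are exactly $\ell<\infty$ of them. If we redefine $\sigma$ on one of them, by any isomorphism onto the same image, we get an automorphism of $T$. In this way we can make $\sigma^\ell$ restrict to any prescribed automorphism of $C$.

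In particular, we can make $C$ a region. Indeed, colour $\bQ$ so that all colours are dense and $x\mapsto x+1$ preserves them, and attach $k_i-1$ copies of $T$ as cones at each point of colour $i$. The result is isomorphic to $T$, and hence to $C$, and the translation extends to an automorphism of it.
\end{remark}

\begin{lemma}\label{lem:dense}
For each $x\in T$, the set of $\sigma\in\Aut(T)$ such that $x$ lies in a piece of $\sigma$ is open and dense.
\end{lemma}
\begin{proof}
The point $x$ lies in a region if and only if there are $y\leq x$ and $n\in\bZ$ with $y<\sigma^ny$ and $\sigma^ny\not\leq x$. This condition is open, and so is periodicity.

For density, let $A\subseteq T$ be finite, and suppose that $x$ lies in no piece of $\sigma$. Put $n=|A|!$ and $y=x\meet\sigma^nx$. The points $y$ and $\sigma^ny$ are both $\leq\sigma^nx$, so they are comparable. If $y<\sigma^ny$, then $\sigma^ny\not\leq x$, so $x$ lies in a region. If $y>\sigma^ny$, the same argument applies to $-n$ and $x\meet\sigma^{-n}x=\sigma^{-n}y$. Hence $\sigma^ny=y$, and $y<x$ since $x$ is not periodic.

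Let $C$ be the cone at $y$ containing $x$. Then $\sigma^nC\neq C$. If the orbit of $C$ has finite length $\ell$, then $\ell$ does not divide $n$, so $\ell>|A|$ and some $\sigma^jC$ misses $A$. By Remark~\ref{rem:surgery}, we can change $\sigma$ on that cone so that $\sigma^\ell$ is the identity on $C$.

If the orbit is infinite, choose a multiple $m\geq2$ of $n$ such that $\sigma^jC$ misses $A$ whenever $|j|\geq m-1$. Redefine $\sigma$ to be $\sigma^{1-2m}$ on $\sigma^{m-1}C$, and $\sigma^{2m+1}$ on $\sigma^{-m-1}C$. This exchanges the images of two cones at $\sigma^{-1}y$, so the result is an automorphism, and $x$ now has period $2m$. In both cases, $x$ becomes periodic and the values on $A$ are unchanged.
\end{proof}

\section{Finding amalgamation bases}\label{sec:bases}

\begin{proposition}\label{prop:base}
Let $\sigma_0\in\Aut(T)$, and let $A\subseteq T$ be finite and nonempty. There are $\sigma\in\Aut(T)$ agreeing with $\sigma_0$ on $A$, a full subtree $S$ with $\sigma S=S$, and a finite set $B$ with $A\subseteq B\subseteq S$, such that the following holds. For every $\tau\in\Aut(T)$ agreeing with $\sigma$ on $B$, there is an embedding $\theta\colon(S,\sigma)\to(T,\tau)$ which is the identity on $B\cup\sigma B$.
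\end{proposition}
\begin{proof}
\textbf{Step 1: the choice of $\sigma$ and $S$.}
Let $\Sigma$ be the set of automorphisms $\sigma$ which agree with $\sigma_0$ on $A$ and for which every point of $A$ lies in a piece. It is nonempty by Lemma~\ref{lem:dense}. For $\sigma\in\Sigma$, only finitely many pieces meet $\bigcup_j\sigma^jA$; call the regions among them \emph{essential}. Choose $\sigma\in\Sigma$ with as few essential regions as possible.

Let $S_1$ be the subtree generated by the pieces meeting $\bigcup_j\sigma^jA$. By Lemma~\ref{lem:pieces}, it is the union of the essential regions and a finite invariant set $X$ of periodic points.

Consider the cones which miss $S_1$ and are based at points of $X$ of finite arity. There are finitely many of them, they are pairwise disjoint, and $\sigma$ permutes them. By Remark~\ref{rem:surgery}, we may change $\sigma$ on them so that each becomes a region. This leaves $\sigma$ unchanged on $S_1$, so it remains in $\Sigma$ with the same essential regions. Let $S$ be the union of $S_1$ and these \emph{added} regions. It is an invariant subtree made of finitely many pieces. It is full, because every cone at a point of a region meets that region.

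\medskip\noindent\textbf{Step 2: the choice of $B$.}
From each $\sigma$-orbit of regions in $S$, choose one region $R(I)$ and a point $x\in I$. Let $\ell$ be the length of the orbit. For one choice of $\varepsilon\in\{\ell,-\ell\}$, the points $x_j=\sigma^{\varepsilon j}x$ increase with $j$, and they are cofinal and coinitial in $I$. Put
\[
\Delta=\{z\in T:z\geq x_0,\ z\not\geq x_1\}.
\]
Then $R(I)$ is the disjoint union of the sets $\sigma^{\varepsilon j}\Delta$. So the union of the regions in its orbit is the disjoint union of the sets $\sigma^i\Delta$, for $i\in\bZ$.

Choose a finite $B\subseteq S$ containing $A$ and $X$ such that, for each of the chosen regions:
\begin{itemize}
\item $\sigma^ix\in B$ whenever $|i|\leq\ell$;
\item if $z\in\Delta$ and $\sigma^jz\in B$, then $\sigma^iz\in B$ for all $i$ between $0$ and $j$, inclusive.
\end{itemize}
Every piece $P\subseteq S$ then has a point $b_P\in B$ on its axis.

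\medskip\noindent\textbf{Step 3: the embedding.}
Let $\tau$ agree with $\sigma$ on $B$. Define $\theta$ to be the identity on $X$, and put $\theta(\sigma^iz)=\tau^iz$ for $z$ in any of the sets $\Delta$. Then $\theta\sigma=\tau\theta$. By the second condition on $B$, the map $\theta$ is the identity on $B$, and hence on $\sigma B$.

For a chosen region $R(I)$, we have $\tau^\varepsilon x=x_1>x$. So $x$ lies on an axis $I'$ of $\tau$, and $R(I')$ is the disjoint union of the sets $\tau^{\varepsilon j}\Delta$. On $\sigma^{\varepsilon j}\Delta\cup\{x_{j+1}\}$, the map $\theta$ agrees with the automorphism $\tau^{\varepsilon j}\sigma^{-\varepsilon j}$. If $z\in\sigma^{\varepsilon j}\Delta$ and $z'\in\sigma^{\varepsilon j'}\Delta$ with $j<j'$, then $z\meet z'=z\meet x_{j+1}$, and the analogous formula holds for $\tau$. Hence $\theta$ maps $R(I)$ isomorphically onto $R(I')$, and $I$ onto $I'$. By equivariance, $\theta$ maps every piece in $S$ isomorphically onto a piece of $\tau$, respecting the axes.

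We check that distinct pieces have distinct images. This is clear for singletons. Next, $\tau\in\Sigma$, and its essential regions are the images of those of $\sigma$. By the minimality of their number, these images are distinct. Finally, let $C$ be an added region, a cone at $y\in X$. The region $\theta C$ is a convex subtree which contains $b_C$ and omits the $\tau$-periodic point $y$. So $\theta C\subseteq C$, whereas the image of any other piece $P$ contains $b_P\notin C$.

By Lemma~\ref{lem:pieces}, $\theta$ is therefore injective. The same lemma, applied to $\sigma$ and to $\tau$ with the same points $b_P$, shows that $\theta$ preserves meets of points from different pieces. In case (1) of that lemma, this is because $\theta$ commutes with $\pi$. In case (2), it is because $b_P\meet b_{P'}$ is a periodic point of $S$, so it belongs to $X$ and is fixed by $\theta$.
\end{proof}

\begin{theorem}\label{thm:trees}
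The class $\cK_\kappa^1$ has JEP and CAP. The tree $\bT_\kappa$ has a generic automorphism and no generic pair.
\end{theorem}
\begin{proof}
For JEP, place two given trees above a new root of arity at least $2$.

For CAP, let $(A,p)\in\cK^1_\kappa$. We may assume that $A$ is a nonempty subtree of $T$. Extend $p$ to $\sigma_0\in\Aut(T)$, and take $\sigma$, $S$ and $B$ from Proposition~\ref{prop:base}. Let $B'$ be the subtree generated by $B\cup\sigma B$, and let $q$ be the restriction of $\sigma$ to the subtree generated by $B$. Then $(B',q)$ extends $(A,p)$.

If $\tau_1,\tau_2\in\Aut(T)$ extend $q$, then $(S,\sigma)$ embeds in each $(T,\tau_j)$ by a map which is the identity on $B'$. By Lemma~\ref{lem:amalg}, these two structures can be amalgamated over $S$. By Remark~\ref{rem:total}, any two extensions of $(B',q)$ can be amalgamated over $(B',q)$. This proves CAP, and Fact~\ref{fact:kr} gives a generic automorphism.

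The points below any given point of $T$ form an infinite linear order, so there is no generic pair by Corollary~\ref{cor:params}.
\end{proof}

\begin{remark}
It was suggested in \cite[Remark 6.12]{KRS19} that partial automorphisms of trees of finite arity $k>2$ might have EAP without CAP. Theorem~\ref{thm:trees} shows that this does not happen.
\end{remark}

\begin{remark}\label{rem:droste}
Let $\kappa=(1,k)$ with $2\leq k\leq\infty$, and let $T_k^-$ be the set of points of the first colour in $\bT_\kappa$, with the order alone. The points of the second colour are exactly the meets of incomparable pairs from $T_k^-$, and they can be compared by comparing their sets of lower bounds in $T_k^-$. So $\Aut(T_k^-)\cong\Aut(\bT_\kappa)$ as topological groups, and $T_k^-$ has a generic automorphism but no generic pair.

The trees $\bT_k$ and $T_k^-$ are Droste's countable $2$-homogeneous trees \cite{Dro85}. In particular, $T_2^-$ is the existentially closed tree in the pure order language \cite{BBPP18}, whose case was raised in \cite[Remark 2.17]{KRS19}.
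\end{remark}

\end{document}
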